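\documentclass[12pt]{amsart}

\usepackage{amsfonts, amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vp}{\varphi}
\newcommand{\dir}{\varinjlim}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Spectral gaps and cohomology]{Spectral gaps and cohomology in one-dimensional substitution tiling spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The gap labelling theorem places the labels of the spectral gaps of a substitution Hamiltonian in the frequency module, a quotient of the first \v{C}ech cohomology of the tiling space. We prove a converse for every primitive substitution and every aperiodic locally constant potential: the labels of the gaps that are actually open generate a subgroup of finite index. We also show that the spectrum of the Hamiltonian, as a subset of the line, determines the inflation factor up to rational powers. For irreducible substitutions and generic potentials depending on two letters, the gaps generate a subgroup of finite index in the whole cohomology group, including the part carried by asymptotic composants.
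\end{abstract}

\maketitle

\section{Introduction}

The \v{C}ech cohomology of a one-dimensional substitution tiling space can be calculated from a finite graph, by the method of Anderson and Putnam (\cite{ap}) or by the more economical one of Barge and Diamond (\cite{bd}). A principal reason for calculating it comes from the theory of quasicrystals. If a Schr\"odinger operator has a potential read off from the tiling, then each gap in its spectrum has a {\em label}, the value of the integrated density of states on the gap. The gap labelling theorem (\cite{bbg2}, \cite{jo}; see \cite{df}) says that all labels lie in the {\em frequency module}, which is the image of the first cohomology group under a natural homomorphism to $\R$.

That theorem forbids gaps but does not produce any, so it leaves open how much of the cohomology the operator sees. The gaps have been described in special cases on two letters, where trace recursions are available: the Morse-Thue and period doubling potentials (\cite{be}, \cite{bbg1}), the Fibonacci potential (\cite{dgy}), and all Sturmian potentials (\cite{bbl}). Every allowed label occurs for a Baire generic continuous potential (\cite{abd}), but this gives no information about a given potential that depends on finitely many tiles. For such a potential and a general primitive substitution, the spectrum is a Cantor set of measure zero (\cite{le}, \cite{ltww}, \cite{dl}), so the labels are dense in $[0,1]$. We know of no earlier general result on the size of the group they generate beyond what density implies. Kellendonk (\cite{ke}) relates certain gaps to Bragg peaks and points out that the mechanism which opens the others is not understood.

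We prove the following for every primitive substitution and every aperiodic locally constant potential, with no condition on the coupling. The labels of the open gaps generate a subgroup of finite index in the frequency module (Theorem \ref{index}); the index need not be one. Moreover, if two such operators have the same spectrum, then the inflation factors of the two substitutions have a common power (Theorem \ref{cobham}). The latter result contains Durand's version of Cobham's theorem for primitive substitutions (\cite{co}, \cite{du}), in which the potentials themselves are assumed equal. It also separates tilings that have the same cohomology and the same frequency module.

The labels do not account for all of the cohomology. Barge and Diamond identified a summand $\Z^l$ that comes from cycles of asymptotic composants. We show by a trace formula that, for generic potentials, the gaps detect this summand too. When the substitution is irreducible, it follows that a fixed multiple of every cohomology class is an integer combination of classes of gaps (Theorem \ref{all}).

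The proofs use no trace map. We measure a gap by its {\em depth}, the least degree of a polynomial that is small on the spectrum and large somewhere in the gap. Potential theory shows that a null set has many gaps of small depth (Section 3). A gap of depth $k$ defines a cocycle on the Barge-Diamond complex of supertiles of length about $k$, and so its label is an algebraic number of controlled complexity (Section 4). The theorems follow on comparing these two facts (Section 5).

\section{Notation and Terminology}

Throughout, $\vp$ is a primitive aperiodic substitution on $\A=\{1,\ldots,d\}$. Its transition matrix $A=(a_{ij})$ counts the letters $i$ in $\vp(j)$. The Perron-Frobenius eigenvalue $\lambda>1$ of $A$ is the {\em inflation factor}, and $D$ is its degree over $\Q$. The other Galois conjugates of $\lambda$ are eigenvalues of $A$, so they have modulus less than $\lambda$. We write $|w|$ for the length of a word $w$. The ratios $|\vp^n(a)|/\lambda^n$ are bounded above and away from zero.

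A word is {\em allowed} if it occurs in some $\vp^n(a)$. Let $W_\vp$ be the set of bi-infinite words all of whose factors are allowed, $\sigma$ the shift on $W_\vp$, and $\T_\vp$ the tiling space. The shift is minimal and uniquely ergodic, and $\mu[w]$ denotes the frequency of $w$. The vector $(\mu[a])_{a\in\A}$ is a right eigenvector of $A$ for $\lambda$, so $\sum_a\mu[a]\,|\vp^n(a)|=\lambda^n$. All frequencies lie in $\Q(\lambda)$. For these facts see \cite[Chapter 5]{qu}.

Let $G$ be the directed graph with vertex set $\A$ and an edge $ab$ from $a$ to $b$ for each allowed word $ab$. It is strongly connected. A {\em loop} is a nonempty word $w=w_1\ldots w_m$ such that $w_1w_2,\ldots,w_{m-1}w_m,w_mw_1$ are allowed. It is a closed directed path in $G$ and has a class $[w]\in H_1(G)$. Loops generate $H_1(G)$, and every nonnegative real 1-cycle is a nonnegative combination of loops.

The complex $K$ of \cite{bd} has an edge $e_a$ for each letter and an edge $e_{ab}$ for each allowed word $ab$. Collapsing each $e_a$ to a point is a homotopy equivalence $K\to G$, and we use it to identify homology and cohomology groups. By \cite[Lemma 2]{bd}, $\T_\vp$ is the inverse limit of a map $f:K\to K$, and $f_*[w]=[\vp(w)]$ for every loop $w$. Thus $\check H^1(\T_\vp)=\dir f^*$. A class is represented by a pair $(n,\kappa)$, where $n\ge0$ and $\kappa$ is an integer valued function on the edges of $G$; the pairs $(n,\kappa)$ and $(n+1,f^*\kappa)$ represent the same class. The group $\check H^1(\T_\vp)$ is torsion free.

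The frequencies $\mu[ab]$ form a strictly positive real 1-cycle $\mu$ on $G$, with $f_*\mu=\lambda\mu$. Define
$$\tau(n,\kappa):=\lambda^{-n}\sum_{ab}\kappa(ab)\mu[ab],\qquad M:=\sum_{ab}\Z\,\mu[ab].$$
Then $\tau:\check H^1(\T_\vp)\to\R$ is a homomorphism. Since $1\in M$ and $\lambda M\subseteq M$, the group $M$ is a lattice of rank $D$ in $\Q(\lambda)$. The {\em frequency module} is
$$\F:=\tau(\check H^1(\T_\vp))=\bigcup_{n\ge0}\lambda^{-n}M.$$
This is the group that appears in the gap labelling theorem (\cite{bbg2}).

The substitution sends a transition $ab$ to the transition formed by the last letter of $\vp(a)$ and the first letter of $\vp(b)$. Let $ER\subseteq K$ be the union of the edges $e_{ab}$ that are periodic under this map, and let $p$ be a common period. We call the elements of $Z_\vp:=H_1(ER)\simeq\Z^l$ {\em asymptotic cycles}. An asymptotic cycle $z=(z_{ab})$ crosses no edge $e_a$, and it satisfies
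\begin{equation}\label{asym}
\sum_b z_{ab}=0\ \text{ for each } a\in\A,\qquad f_*^pz=z.
\end{equation}
If $c$ is represented by $(n,\kappa)$ with $p$ dividing $n$, put $\langle c,z\rangle:=\kappa(z)$. This defines a homomorphism
$$\res:\check H^1(\T_\vp)\to\operatorname{Hom}(Z_\vp,\Z)\simeq\Z^l.$$
The exact sequence in the proof of \cite[Theorem 4]{bd} says that $\res$ is onto and that its kernel is a quotient of $\dir A^t$.

A {\em potential} is a locally constant function $V:W_\vp\to\R$. Thus $V(x)=v(x_{-R}\ldots x_R)$ for some $R\ge0$ and some function $v$, which we extend by zero to words that are not allowed. The potential is {\em aperiodic} if the sequence $(V(\sigma^jx))_{j\in\Z}$ is not periodic for one, and hence every, $x$. An injective function of $x_0$ is an example. The {\em Hamiltonians} of $(\vp,V)$ are the operators
$$(H_x\psi)(j)=\psi(j+1)+\psi(j-1)+V(\sigma^jx)\psi(j)$$
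on $\ell^2(\Z)$, for $x\in W_\vp$. They have a common spectrum $\Sigma$. The integrated density of states $N:\R\to[0,1]$ is continuous and nondecreasing, and the support of $dN$ is $\Sigma$ (see \cite{df}). A {\em gap} is a bounded component $g$ of $\R\setminus\Sigma$. Its length is $|g|$, and its {\em label} $N(g)$ is the value of $N$ on $g$. Distinct gaps have distinct labels.

We need one substantial result about these operators (\cite{le}; see also \cite{dl}): {\em if $V$ is aperiodic, then $\Sigma$ is a Cantor set of Lebesgue measure zero, and the Lyapunov exponent vanishes on $\Sigma$.} This holds for every aperiodic linearly repetitive subshift over a finite subset of $\R$, and the sequences $(V(\sigma^jx))_j$ form such a subshift. By the Thouless formula, the Lyapunov exponent at $E$ is $\int\log|E-t|\,dN(t)$. So $dN$ has constant logarithmic potential on $\Sigma$ and is the equilibrium measure of $\Sigma$. In particular, {\em $\Sigma$ determines $N$.}

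The letter $C$ denotes a positive constant that may change from line to line. It may depend on the substitution and the potential, but never on an energy $E$, a gap, or a level $n$.

\section{The gaps and their depths}

In this section $\Sigma$ may be any nonempty compact subset of $\R$ without isolated points. Write $\|r\|_\Sigma:=\max_\Sigma|r|$. A point $E\in\R$ is {\em visible in degree $k$} if there is a nonzero real polynomial $r$ of degree at most $k$ with
$$|r(E)|\ge2\,\|r\|_\Sigma.$$
Every $E\notin\Sigma$ is visible in some degree: take a high power of $L-(t-E)^2$, with $L$ large. The {\em depth} $k(g)\ge 1$ of a gap $g$ is the least degree in which some point of $g$ is visible. Let $J(k)$ be the number of gaps of depth at most $k$, and let $Y_k$ be the convex hull of $\Sigma$ with these gaps removed.

If $Y$ is a finite union of nondegenerate compact intervals, $\omega_Y$ denotes its equilibrium measure. This is an absolutely continuous probability measure on $Y$, and (\cite[Theorem IV.1.6(e)]{st})
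\begin{equation}\label{mono}
Y'\subseteq Y\quad\text{implies}\quad\omega_Y\le\omega_{Y'}\ \text{ on } Y'.
\end{equation}

\begin{lemma}\label{step}
If $J(2k)<\infty$, then $\omega_{Y_k}(Y_k\setminus Y_{2k})\le24\,J(2k)/k$.
\end{lemma}

Proof: Put $Y=Y_k$. Let $T$ be the Chebyshev polynomial of $Y$ of degree $k$, that is, the monic polynomial of least supremum norm on $Y$, rescaled so that this norm is 1. Let $B=T^{-1}([-1,1])$. We use the following consequences of the alternation theorem (\cite[Section 2]{csz}). The set $B$ is real, contains $Y$, and lies in the convex hull of $Y$. Its equilibrium measure and Green function are
$$d\omega_B=\frac{|T'(t)|\,dt}{\pi k\sqrt{1-T(t)^2}},\qquad \cG(z)=\frac1k\log\Big|T(z)+\sqrt{T(z)^2-1}\Big|.$$
Each gap of $Y$ has $\omega_B$-measure at most $1/k$, and so does each interval that contains no zero of $T$. The function $\cG$ vanishes on $B$, is positive and harmonic off $B$, and differs by a constant from $\int\log|z-s|\,d\omega_B(s)$.

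Let $g$ be a gap of $\Sigma$ with $k(g)>k$, so that $g\subseteq Y\subseteq B$. Put $m=k\,\omega_B(g)$. We claim that $m<24$. For $t\in g$ we have $\cG(t)=0$, and therefore
$$\cG(t+i|g|)=\frac12\int\log\Big(1+\frac{|g|^2}{(t-s)^2}\Big)d\omega_B(s)\ge\frac{\log2}{2}\,\omega_B(g)\ge\frac{m}{3k}.$$
By the Poisson representation of a positive harmonic function in the upper half plane, $\cG(t+iy)/y$ is nonincreasing in $y>0$. Letting $y\to0$ gives
\begin{equation}\label{dens}
\frac{|T'(t)|}{\sqrt{1-T(t)^2}}\ge\frac{m}{3|g|}\qquad\text{for } t\in g \text{ with } |T(t)|<1.
\end{equation}
Suppose $m\ge24$. By (\ref{dens}), the middle half of $g$ has $\omega_B$-measure at least $m/(6\pi k)>1/k$, so it contains a zero $t_0$ of $T$. The polynomial $r(t)=T(t)/(t-t_0)$ satisfies $\|r\|_\Sigma\le4/|g|$, while $|r(t_0)|=|T'(t_0)|\ge8/|g|$ by (\ref{dens}). This contradicts $k(g)>k$ and proves the claim.

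By (\ref{mono}), $\omega_Y-\omega_B|_Y$ is a positive measure. Its total mass is $\omega_B(B\setminus Y)\le J(k)/k$. The set $Y_k\setminus Y_{2k}$ consists of $J(2k)-J(k)$ gaps to which the claim applies. Hence
$$\omega_Y(Y_k\setminus Y_{2k})\le\frac{24\,(J(2k)-J(k))}{k}+\frac{J(k)}{k}\le\frac{24\,J(2k)}{k}.$$
\qed

\medskip

The next result is a relative of the classical fact that Parreau-Widom sets have positive measure (for these sets see \cite{csz}). The reciprocal depth of a gap takes the place of the critical value of the Green function in it.

\begin{theorem}\label{diverge}
If $\Sigma$ has Lebesgue measure zero, then $\sum_g1/k(g)=\infty$, the sum being over all gaps.
\end{theorem}

Proof: Suppose the sum is finite. Then every $J(k)$ is finite, and
$$\sum_{i\ge0}\frac{J(2^{i+1})}{2^i}\le4\sum_g\frac1{k(g)}<\infty.$$
The sets $X_i=Y_{2^i}$ decrease to $\Sigma$, and $\omega_{X_j}(\Sigma)=0$ by absolute continuity. By (\ref{mono}) and Lemma \ref{step}, for every $j$,
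$$1=\sum_{i\ge j}\omega_{X_j}(X_i\setminus X_{i+1})\le\sum_{i\ge j}\omega_{X_i}(X_i\setminus X_{i+1})\le24\sum_{i\ge j}\frac{J(2^{i+1})}{2^i}.$$
The right side tends to zero as $j\to\infty$, a contradiction. \qed

\section{The gap classes and their labels}

From now on, $V$ is an aperiodic potential and $\Sigma$ is the spectrum of $(\vp,V)$.

For any nonempty word $w$, allowed or not, repeat $w$ periodically and read off a potential by the rule $v$. Let $H_w$ be the resulting operator on $\ell^2(\Z/|w|\Z)$, and let $\nu_E(w)$ be the number of its eigenvalues that are at most $E$, counted with multiplicity. This number is nondecreasing in $E$ and is unchanged by cyclic permutation of $w$. The matrices $H_{uw}$ and $H_u\oplus H_w$ differ only in rows and columns near the ends of $u$ and $w$, and their difference has rank at most $4R+4$. Hence
\begin{equation}\label{quasi}
|\nu_E(uw)-\nu_E(u)-\nu_E(w)|\le4R+4.
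\end{equation}
By unique ergodicity and the continuity of $N$,
\begin{equation}\label{ids}
\nu_E(w)/|w|\to N(E)\quad\text{as } |w|\to\infty \text{ through allowed words.}
\end{equation}

We say that $E$ is {\em visible at level $n$} if it is visible in some degree $k$ with
$$4k+2R\le\min_{a\in\A}|\vp^n(a)|.$$
Every $E\notin\Sigma$ is visible at all sufficiently high levels. At such a level, the error in (\ref{quasi}) disappears. The proof adapts the rotation homotopy of $K$-theory.

\begin{lemma}\label{splice}
If $E$ is visible at level $n$, and $u$ and $w$ are loops with the same first letter, then
$$\nu_E(\vp^n(uw))=\nu_E(\vp^n(u))+\nu_E(\vp^n(w)).$$
\end{lemma}

Proof: Let $k$ and $r$ be as in the definition of visibility, and let $a$ be the common first letter. Move the first $2k+R$ letters of $\vp^n(u)$ to its end, obtaining a word $y_1$, and obtain $y_2$ from $\vp^n(w)$ in the same way. Then $y_1y_2$ is a cyclic permutation of $\vp^n(uw)$. The periodic extensions of $y_1$ and $y_2$ have two properties.
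\begin{itemize}
\item[(i)] They agree on the positions $-2k-R\le j<2k+R$, where both spell a prefix of $\vp^n(a)$.
\item[(ii)] All their factors of length at most $4k+2R$ are allowed, since each lies in $\vp^n(bc)$ for some edge $bc$ of $G$.
\end{itemize}

Label the sites of $y_i$ by $(j,i)$, with $j$ taken modulo $|y_i|$. By (i), the matrices $H_{y_1}\oplus H_{y_2}$ and $H_{y_1y_2}$ have the same diagonal. They differ only in the $2\times2$ block that joins $(-1,1),(-1,2)$ to $(0,1),(0,2)$, and in its adjoint. This block is the identity in the first matrix and the transposition in the second. For a unitary $2\times2$ matrix $U$, let $H(U)$ be the Hermitian matrix in which the block is $U$. We claim that
\begin{equation}\label{norm}
\|r(H(U))\|\le\sqrt3\,\|r\|_\Sigma.
\end{equation}

Partition the sites into cells. One cell is $I_0=\{(j,i):-k\le j<k,\ i=1,2\}$. The remaining sites of each $y_i$ are divided into intervals of length between $k$ and $2k$. If $\psi$ is supported in a cell $I$, then $r(H(U))\psi$ is a sum over paths of at most $k$ steps starting in $I$. So it is supported in the $k$-neighborhood $I^+$ of $I$, and each site lies in at most three of the sets $I^+$.

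If $I\ne I_0$, these paths do not pass through the block $U$. By (ii), the same vector is obtained by applying $r(H_x)$ to $\psi$ for a suitable $x\in W_\vp$. If $I=I_0$, then by (i) the two sheets of $I_0^+$ carry the same allowed potential. The change of basis that acts by $U$ on each pair $(j,1),(j,2)$ with $0\le j<2k$ then turns $H(U)$, as far as these paths are concerned, into $H_x\oplus H_x$. In both cases $\|r(H(U))\psi\|\le\|r\|_\Sigma\|\psi\|$, by the spectral theorem for $H_x$. For a general $\psi=\sum_I\psi_I$, the Cauchy-Schwarz inequality gives
$$\|r(H(U))\psi\|^2\le3\sum_I\|r(H(U))\psi_I\|^2\le3\,\|r\|_\Sigma^2\|\psi\|^2,$$
which is (\ref{norm}).

Since $|r(E)|\ge2\|r\|_\Sigma>0$, it follows that $E$ is not an eigenvalue of any $H(U)$. The unitary group is connected, so the number of eigenvalues of $H(U)$ below $E$ does not depend on $U$. \qed

\begin{prop}\label{class}
If $E$ is visible at level $n$, there is an integer cochain $\kappa$ on $G$ such that $\kappa([w])=\nu_E(\vp^n(w))$ for every loop $w$, and
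\begin{equation}\label{eps}
\kappa(ab)=\nu_E(\vp^n(a))+\epsilon(ab),\qquad|\epsilon(ab)|\le C.
\end{equation}
The class $c_E\in\check H^1(\T_\vp)$ of $(n,\kappa)$ depends only on the component of $\R\setminus\Sigma$ containing $E$, and $\tau(c_E)=N(E)$.
\end{prop}

Proof: For a loop $w=w_1\ldots w_m$, put
$$\rho(w)=\nu_E(\vp^n(w))-\sum_i\nu_E(\vp^n(w_i)).$$
By (\ref{quasi}), $|\rho(w)|\le C|w|$. As a function of closed directed paths, $\rho$ is cyclically invariant, and by Lemma \ref{splice} it is additive on closed paths based at the same vertex. So if $\alpha,\gamma$ are nonempty paths from $1$ to $b$, and $\beta,\delta$ are nonempty paths from $b$ to $1$, then
\begin{equation}\label{exch}
\rho(\alpha\beta)+\rho(\gamma\delta)=\rho(\alpha\beta\gamma\delta)=\rho(\beta\gamma\delta\alpha)=\rho(\gamma\beta)+\rho(\alpha\delta).
\end{equation}
For each letter $a$, fix nonempty paths $P_a$ from $1$ to $a$ and $Q_a$ from $a$ to $1$. For a path $\pi$ from $a$ to $b$, set
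$$\epsilon(\pi)=\rho(P_a\pi Q_b)-\rho(P_bQ_b).$$
If $\pi'$ runs from $b$ to $c$, then (\ref{exch}), with $\alpha=P_a\pi$, $\beta=Q_b$, $\gamma=P_b$ and $\delta=\pi'Q_c$, gives $\epsilon(\pi\pi')=\epsilon(\pi)+\epsilon(\pi')$. If $\pi$ is closed, cyclic invariance and additivity give $\epsilon(\pi)=\rho(\pi)$. On single edges $\epsilon$ is bounded, because only a fixed finite set of loops is involved. Thus (\ref{eps}) defines the required $\kappa$.

Since $f_*[w]=[\vp(w)]$, the cochain obtained at level $n+1$ is cohomologous to $f^*\kappa$. So $c_E$ does not depend on $n$. Now take longer and longer allowed words $w$ that are loops. Then $[w]/|w|\to\mu$ and $|\vp^n(w)|/|w|\to\lambda^n$, and (\ref{ids}) gives $\kappa(\mu)=\lambda^nN(E)$. That is, $\tau(c_E)=N(E)$.

Finally, let $E<E'$ lie in the same component of $\R\setminus\Sigma$, with cochains $\kappa,\kappa'$ at a common level. Then $\kappa'-\kappa$ is nonnegative on loops and vanishes on $\mu$. For any loop $w$, the cycle $\mu-t[w]$ is nonnegative for small $t>0$, so it is a nonnegative combination of loops. Hence $\kappa'-\kappa$ vanishes on $[w]$, and $c_E=c_{E'}$. \qed

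\medskip

For a gap $g$, the {\em gap class} $c_g$ is $c_E$ for any $E\in g$. The identity $N(g)=\tau(c_g)$ recovers the gap labelling theorem in this setting. What we have gained is control of the level at which $c_g$ is represented, and this has arithmetic consequences.

\begin{prop}\label{digits}
There are a finite set $\cD\subseteq M$ and an exponent $0<s<1$ with the following property. Suppose $E<E'$ are visible at level $n$, and put $\xi=\lambda^n(N(E')-N(E))$. Let $j\ge0$ be the least integer with $\xi\le\lambda^j$. Then
$$\xi=\sum_{i=0}^jd_i\lambda^i\quad\text{with } d_i\in\cD.$$
In particular $\xi\in M$. If $\xi\ne0$, then
\begin{equation}\label{conj}
\xi\ge C^{-1}\qquad\text{and}\qquad|\iota(\xi)|\le C\xi^s
\end{equation}
for every embedding $\iota:\Q(\lambda)\to\mathbb C$ other than the inclusion.
\end{prop}

Proof: For any real $E$ and any $m\ge0$, define
$$N_m(E)=\lambda^{-m}\sum_{a\in\A}\mu[a]\,\nu_E(\vp^m(a)).$$
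By (\ref{quasi}), $\nu_E(\vp^{m+1}(b))$ differs from $\sum_ia_{ib}\,\nu_E(\vp^m(i))$ by a bounded integer. Since $\sum_ba_{ib}\,\mu[b]=\lambda\mu[i]$, the numbers
\begin{equation}\label{d1}
\lambda^{m+1}\big(N_{m+1}(E)-N_m(E)\big)
\end{equation}
lie in a fixed finite subset of $M$. By (\ref{ids}), $N_m(E)\to N(E)$, and so $|N(E)-N_m(E)|\le C\lambda^{-m}$. If $E$ is visible at level $n$, then by Proposition \ref{class}
\begin{equation}\label{d2}
\lambda^n\big(N(E)-N_n(E)\big)=\sum_{ab}\epsilon(ab)\mu[ab],
\end{equation}
which also lies in a fixed finite subset of $M$.

Since $\xi\le\lambda^n$, we have $j\le n$. Take $m=n-j$, so that $\lambda^m(N(E')-N(E))\le1$. Then
\begin{equation}\label{d3}
\lambda^m\big(N_m(E')-N_m(E)\big)=\sum_a\mu[a]\big(\nu_{E'}(\vp^m(a))-\nu_E(\vp^m(a))\big)
\end{equation}
is at most $C$. The integers in parentheses on the right are nonnegative, so they are bounded, and (\ref{d3}) takes only finitely many values. The expansion of $\xi$ is obtained by telescoping from level $m$ to level $n$, using (\ref{d3}), (\ref{d1}) and (\ref{d2}).

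If $0<\xi\le1$, then $j=0$ and $\xi\in\cD$. This gives the lower bound in (\ref{conj}), and hence $\lambda^j\le C\xi$ whenever $\xi\neq0$. Choose $0<s<1$ so that $\lambda^s$ exceeds the moduli of the other conjugates of $\lambda$. Then $|\iota(\xi)|\le C\lambda^{sj}\le C\xi^s$. \qed

\section{The spectrum and the cohomology}

Call a set $\cS$ of gaps {\em large} if $\sum_{g\in\cS}1/k(g)=\infty$. By Theorem \ref{diverge}, the set of all gaps is large. Let $\cS_n$ consist of the gaps in $\cS$ that contain a point visible at level $n$. A gap $g\in\cS$ belongs to $\cS_n$ as soon as $\lambda^n\ge Ck(g)$. So if $\cS$ is large, then
\begin{equation}\label{many}
\sum_n\lambda^{-n}\,\#\cS_n=\infty.
\end{equation}
In particular, there are infinitely many $n$ with $\#\cS_n\ge\lambda^n/n^2$. We call these levels {\em good} for $\cS$.

We can now prove the converse to the gap labelling theorem.

\begin{theorem}\label{index}
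Let $\vp$ be a primitive aperiodic substitution and $V$ an aperiodic locally constant potential. Then the labels of the gaps generate a subgroup of finite index in the frequency module $\F$. More generally, so do the differences $N(g)-N(g')$, $g,g'\in\cS$, for any large set $\cS$ of gaps.
\end{theorem}

Proof: Let $\Gamma\subseteq\F$ be the group generated by these differences. We first show that for every sufficiently high good level $n$ there is a positive integer $e_n\le n^C$ with
\begin{equation}\label{en}
e_n\lambda^{-n}M\subseteq\Gamma.
\end{equation}

The numbers $\lambda^nN(g)$, $g\in\cS_n$, lie in $[0,\lambda^n]$, and by (\ref{conj}) they are at least $C^{-1}$ apart. Suppose $4n^2\le t\le\lambda^n$, and cover $[0,\lambda^n]$ by at most $2\lambda^n/t$ intervals of length $t$. One of these intervals contains at least $t/(2n^2)\ge2$ of the numbers. The difference $\xi$ between the largest and the smallest of them satisfies
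$$\xi\in M\cap\lambda^n\Gamma,\qquad t/(Cn^2)\le\xi\le t,$$
as well as (\ref{conj}). Fix an integer $L\ge4$ with $L(1-s)>3D^2$. Apply this construction with $t_i=n^{L^i}$, for $i=1,\ldots,D$. For large $n$ we obtain $\xi_1,\ldots,\xi_D$ with
$$t_i^{1/3}\le\xi_i\le t_i.$$
All conjugates of $\xi_i$ have modulus at most $Ct_i$, and hence so do its coordinates in a fixed basis of $M$.

We claim that the $\xi_i$ are linearly independent over $\Q$ when $n$ is large. Otherwise, for some $1\le i<D$, the numbers $\xi_1,\ldots,\xi_i$ are independent and $\xi_{i+1}$ lies in their span. By Cramer's rule, there is a nonzero homomorphism $M\to\Z$ that vanishes on $\xi_1,\ldots,\xi_i$ and has coefficients of modulus at most $Ct_i^D$. It has the form $x\mapsto\Tr(\zeta x)$, where $\Tr$ is the trace from $\Q(\lambda)$ to $\Q$ and $\zeta\ne0$ lies in the lattice dual to $M$. All conjugates of $\zeta$ have modulus at most $X=Ct_i^D$. The field norms of the nonzero elements of a fixed lattice are bounded away from zero, so $|\zeta|\ge C^{-1}X^{1-D}$. Now $\Tr(\zeta\xi_{i+1})=0$ and (\ref{conj}) give
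$$C^{-1}X^{1-D}\,\xi_{i+1}\le|\zeta\xi_{i+1}|\le CX\,\xi_{i+1}^s.$$
Therefore $t_i^{L(1-s)/3}\le\xi_{i+1}^{1-s}\le Ct_i^{D^2}$. This is false for large $n$, which proves the claim. The $\xi_i$ thus generate a subgroup of $M$ of index $e_n\le Ct_D^D$, and (\ref{en}) follows.

It remains to remove the dependence of $e_n$ on $n$. Fix one level at which (\ref{en}) holds, and let $e$ be the corresponding integer. Since $\lambda M\subseteq M$, we have $eM\subseteq\Gamma$. Let $n$ be another high good level. The ring $\Z[\lambda]/e_n\Z[\lambda]$ has $e_n^D$ elements. The descending chain of its ideals generated by $1,\lambda,\lambda^2,\ldots$ is constant once two consecutive terms agree, and each proper step at least halves the cardinality. So the chain is constant from some $i\le D\log_2e_n\le C\log n$ on. Hence
$$\lambda^i=\lambda^nx+e_ny\quad\text{for some } x,y\in\Z[\lambda].$$
As $M$ is a $\Z[\lambda]$-module,
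$$e\lambda^{i-n}M\subseteq eM+e_n\lambda^{-n}M\subseteq\Gamma.$$
Since $n-i\to\infty$ along the good levels, $e\F\subseteq\Gamma$. Finally, $\F$ is an increasing union of lattices of rank $D$, so $\F/e\F$ has at most $e^D$ elements. \qed

\medskip

Since $\Sigma$ determines the labels, it determines $\F$ up to commensurability, and so it determines the field $\Q(\lambda)$. But $\Sigma$ also determines the depths, and together labels and depths give more.

\begin{theorem}\label{cobham}
Let $\vp$ and $\vp'$ be primitive aperiodic substitutions with inflation factors $\lambda$ and $\lambda'$, and let $V$ and $V'$ be aperiodic locally constant potentials for them. If the Hamiltonians of $(\vp,V)$ and $(\vp',V')$ have the same spectrum, then $\lambda^a=(\lambda')^b$ for some positive integers $a$ and $b$.
\end{theorem}

Proof: The two systems have the same gaps, with the same depths and the same labels. Let $\cS$ be the set of all gaps, and let $n$ be a high good level for $\cS$ and $\vp$. Two gaps in $\cS_n$ have labels that differ by some $\delta$ with $0<\delta\le2n^2\lambda^{-n}$. These gaps have depth at most $C\lambda^n$. So they contain points that are visible for $\vp'$ at a level $n'$ with
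$$C^{-1}\lambda^n\le(\lambda')^{n'}\le C\lambda^n.$$
Apply Proposition \ref{digits} to each system. The numbers $\xi=\lambda^n\delta$ and $\xi'=(\lambda')^{n'}\delta$ lie in fixed lattices in $\Q(\lambda)$ and $\Q(\lambda')$, and all their conjugates have modulus at most $Cn^2$. Their logarithmic Weil heights (see \cite[Chapter 1]{bg}) therefore satisfy $h(\xi),h(\xi')\le C\log n$. Consequently
\begin{equation}\label{height}
h\big(\lambda^n(\lambda')^{-n'}\big)=h(\xi/\xi')\le C\log n.
\end{equation}

Let $|\cdot|_\wp$ run over the normalized absolute values of $\Q(\lambda,\lambda')$, and define a seminorm on $\R^2$ by the finite sum
$$\|(x,y)\|=\frac12\sum_\wp\big|\,x\log|\lambda|_\wp-y\log|\lambda'|_\wp\,\big|.$$
By the product formula, $\|(a,b)\|=h(\lambda^a(\lambda')^{-b})$ for integers $a$ and $b$. Dividing (\ref{height}) by $n$ and letting $n\to\infty$ shows that the seminorm vanishes at $(1,\log\lambda/\log\lambda')$. By Dirichlet's approximation theorem, there are pairs $(a,b)$ of positive integers arbitrarily close to the line spanned by this vector. For these pairs, $h(\lambda^a(\lambda')^{-b})$ is arbitrarily small. By the theorems of Northcott and Kronecker, a nonzero element of a fixed number field with sufficiently small height is a root of unity. Since $\lambda^a(\lambda')^{-b}$ is positive, it equals 1. \qed

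\medskip

When $\lambda$ is a Pisot number, that is, when its other conjugates lie in the open unit disc, we can compare the number of open gaps with the number of allowed labels. For $B>0$, let $\F_n(B)$ be the set of $\alpha\in\lambda^{-n}M\cap[0,1]$ such that $|\iota(\lambda^n\alpha)|\le B$ for every embedding $\iota$ other than the inclusion. In the Pisot case, every element of $\F\cap[0,1]$ lies in the finite set $\F_n(B)$ for all large $n$.

\begin{corollary}
Suppose $\lambda$ is a Pisot number and $V$ is aperiodic. Let $\delta_n$ be the proportion of the elements of $\F_n(B)$ that are labels of gaps. If $B$ is sufficiently large, then $\sum_n\delta_n=\infty$.
\end{corollary}

Proof: Let $\cS$ be the set of all gaps. Apply Proposition \ref{digits} with $E$ so far below $\Sigma$ that it is visible in degree 1. The expansion given there shows that the labels of the gaps in $\cS_n$ lie in $\F_n(B)$, for some $B$ independent of $n$. Counting lattice points in a box gives $\#\F_n(B)=O(\lambda^n)$ for fixed $B$. Now use (\ref{many}). \qed

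\medskip

We turn to the asymptotic cycles. In the rest of the paper, a {\em two-letter potential} is one of the form $V(x)=v(x_0x_1)$. The argument for the next lemma is that of Krein's trace formula for the spectral shift function.

\begin{lemma}\label{trace}
Let $z$ be an asymptotic cycle. Then $\langle c_g,z\rangle$ is bounded as $g$ ranges over the gaps. If $V$ is an aperiodic two-letter potential, then
$$\sum_g|g|\,\langle c_g,z\rangle=-\sum_{ab}z_{ab}\,v(ab).$$
\end{lemma}

Proof: Write $z=\sum_im_i[w^{(i)}]$, with loops $w^{(i)}$ and integers $m_i$. For large multiples $n$ of $p$, put
$$\eta_n(E)=\sum_im_i\,\nu_E(\vp^n(w^{(i)})).$$
By (\ref{asym}), each letter occurs in the loops $w^{(i)}$ with total weight zero. So (\ref{quasi}) bounds $\eta_n(E)$ independently of $n$ and $E$. For the same reason $\sum_im_i|\vp^n(w^{(i)})|=0$, so that $\eta_n$ vanishes outside a fixed bounded interval. If $E\notin\Sigma$, then $\eta_n(E)=\langle c_E,z\rangle$ for large $n$, by Proposition \ref{class}. This proves the first assertion. It also shows that $\langle c_E,z\rangle=0$ on the two unbounded components of $\R\setminus\Sigma$.

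Now let $V$ be a two-letter potential, and regard $v$ as a real cochain on $G$. For a loop $w$ of length at least 2 and any $E_0$ above the eigenvalues of $H_w$,
$$\int_{-\infty}^{E_0}\nu_E(w)\,dE=E_0|w|-\tr H_w=E_0|w|-v([w]).$$
Hence $\int\eta_n(E)\,dE=-v(f_*^nz)=-v(z)$. Since $\Sigma$ has measure zero, the formula follows by dominated convergence. \qed

\begin{theorem}\label{all}
Let $\vp$ be a primitive aperiodic substitution, and let $V$ be a two-letter potential whose values $v(ab)$ on the allowed words are linearly independent over $\Q$. Then the vectors $(\tau(c_g),\res c_g)$ generate a subgroup of finite index in $\F\oplus\Z^l$. If the characteristic polynomial of $A$ is irreducible over $\Q$, apart from a power of the variable, then the gap classes generate a subgroup of finite index in $\check H^1(\T_\vp)$.
\end{theorem}

Proof: The values $v(ab)$ are distinct, so $V$ is aperiodic. Let $\Lambda$ be the group generated by the gap classes. By Lemma \ref{trace}, each nonzero asymptotic cycle pairs nontrivially with some gap class. So $\res\Lambda$ has finite index in $\Z^l$.

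By the same lemma, $\res c_g$ takes only finitely many values. It is therefore constant on some large set $\cS$ of gaps. The differences $c_g-c_{g'}$, for $g,g'\in\cS$, lie in $\Lambda\cap\ker(\res)$. By Theorem \ref{index}, their images under $\tau$ generate a subgroup of finite index in $\F$. Together, these two facts prove the first assertion.

Under the hypothesis on $A$, the group $\dir A^t$ has rank $D$, so $\ker(\res)$ has rank at most $D$. By (\ref{asym}), the class of the constant cochain 1 at level $n$ lies in $\ker(\res)$, and its image under $\tau$ is $\lambda^{-n}$. So $\tau(\ker(\res))$ has rank $D$. As $\ker(\res)$ is torsion free, $\tau$ is injective on it. Thus $(\tau,\res)$ embeds $\check H^1(\T_\vp)$ in $\F\oplus\Z^l$, and the second assertion follows from the first. \qed

\medskip

Note: The hypothesis on $A$ is used only in the last paragraph. For a general $A$, the map $(\tau,\res)$ can have a kernel. We have not been able to decide whether the gap classes of a generic potential span this kernel as well.

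\begin{example} A non-Pisot substitution: \end{example}
Let $\vp(1)=1222$ and $\vp(2)=1$, so that $\lambda=(1+\sqrt{13})/2$. The tiling flow has no nonconstant eigenfunctions (\cite{so}), so there are no nontrivial Bragg peaks to suggest where gaps should open. Nevertheless, by Theorem \ref{index}, the labels of any aperiodic potential span $\Q(\sqrt{13})$. Since $\lambda$ is not a unit, the group they generate is not finitely generated.

\begin{example} Equal cohomology, different spectra: \end{example}
Let $\vp(1)=111222$, $\vp(2)=112122$, and let $\vp'(1)=1^62^6$, $\vp'(2)=1^5\,2\,1\,2^5$, where exponents denote repetition. Both substitutions are aperiodic, because the images of the allowed words $11$ and $12$ under high powers are distinct words of equal length with a long common prefix. In both cases $ER$ is the single edge $e_{21}$. By \cite[Theorem 4]{bd}, the first cohomology groups are $\Z[1/6]$ and $\Z[1/12]=\Z[1/6]$, and in both cases $\tau$ is an isomorphism onto $\F=\Z[1/6]$. So the gap labelling theorem allows exactly the same labels. The inflation factors are 6 and 12. By Theorem \ref{cobham}, no aperiodic potential for $\vp$ gives the same spectrum as an aperiodic potential for $\vp'$.

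\begin{example} The Morse-Thue substitution: \end{example}
For $\vp(1)=12$, $\vp(2)=21$, we have $\check H^1(\T_\vp)\simeq\Z[1/2]\oplus\Z$ (\cite{bd}), while $\F=\frac13\Z[1/2]$ has rank one. The asymptotic cycles are the multiples of $z=e_{11}-e_{12}+e_{22}-e_{21}$. For an aperiodic two-letter potential, Lemma \ref{trace} reads
$$\sum_g|g|\,\langle c_g,z\rangle=v(12)+v(21)-v(11)-v(22).$$
The characteristic polynomial is $t(t-2)$. So whenever the right side is nonzero, the proof of Theorem \ref{all} shows that the gap classes generate a subgroup of finite index in the whole rank two group.

\begin{example} Index greater than one: \end{example}
The cube of the Fibonacci substitution is $1\mapsto12112$, $2\mapsto121$, and both images have odd length. Give each letter one of two colors. Define $\vp$ on the four colored letters by coloring each image alternately, starting with the color of the letter being replaced. Then $\vp$ is primitive and aperiodic, and colors alternate in every allowed word, so $1/2\in\F$. A potential that ignores the colors has all its labels in the Fibonacci frequency module $\Z[(1+\sqrt5)/2]$, which does not contain $1/2$. Thus ``finite index'' cannot be replaced by equality in Theorem \ref{index}.

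\end{document}
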